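\documentclass{amsart}
\usepackage{amssymb}
\usepackage[margin=1.3in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\om}{\omega}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title[The Hofer--Zehnder conjecture without semisimplicity]{On the Hofer--Zehnder conjecture for monotone symplectic manifolds without semisimplicity}
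\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Hofer--Zehnder conjecture for strongly non-degenerate Hamiltonian diffeomorphisms of all closed monotone symplectic manifolds of dimension at most eight and, more generally, of those of dimension $2n$ with minimal Chern number at least $n-3$. Such a map has infinitely many periodic points as soon as its contractible fixed points outnumber the total Betti number. Nothing is assumed about quantum cohomology, and no bound on the boundary depth is used. The proof compares two computations of the determinant of the $\Z_2$-equivariant pair-of-pants product, one from the indices of the orbits and one from commutative algebra in characteristic two.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Introduction and Main Results}
The Poincar\'e--Birkhoff theorem began a series of results in which a little information about an area-preserving map forces orbits of arbitrarily long period. One of the sharpest is due to Franks \cite{Fr1,Fr2}: a Hamiltonian diffeomorphism of $S^2$ has either exactly two periodic points or infinitely many. Two is the number of fixed points required by the Arnol'd conjecture. For non-degenerate maps in higher dimensions the corresponding lower bound is the total Betti number, as Floer proved for monotone manifolds \cite{Fl}. Hofer and Zehnder \cite[p.~263]{HZ} proposed that a map which exceeds the Arnol'd bound always has infinitely many periodic points. We study the non-degenerate form of their conjecture. Throughout, $\Fix(\phi)$ is the set of contractible fixed points of $\phi$.

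\begin{conj}[Hofer--Zehnder]\label{conj}
Let $\phi$ be a strongly non-degenerate Hamiltonian diffeomorphism of a closed symplectic manifold $M$. If $\#\Fix(\phi)>\dim H_*(M;\Q)$, then $\phi$ has infinitely many periodic points.
\end{conj}

The first higher-dimensional result is Shelukhin's \cite{Sh}. He proved the conjecture, in a homological form that allows degenerate points, for monotone manifolds whose even quantum cohomology is semisimple. Other proofs of versions of his theorem were given by \c{C}ineli, Ginzburg and G\"urel \cite{CGG1} and by Allais \cite{Al}. Atallah and Lou \cite{AL} extended it to semipositive manifolds, and Bai and Xu \cite{BX1} treated all toric manifolds by deforming to a semisimple ring. Bai, Shelukhin, Wilkins and Xu \cite{BSWX} observe that the foundations in \cite{BX2} carry the semisimple case over to arbitrary closed manifolds. All of these results rest on a uniform bound for the boundary depth, which semisimplicity provides. We prove a theorem with no hypothesis of this kind.

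\begin{thm}\label{main}
Let $(M,\om)$ be a closed monotone symplectic manifold of dimension $2n$ with minimal Chern number $N\ge n-3$. Then every strongly non-degenerate Hamiltonian diffeomorphism $\phi$ of $M$ with
\[
\#\Fix(\phi)>\dim H_*(M;\Q)
\]
has infinitely many contractible periodic points. In particular, Conjecture \ref{conj} holds for every closed monotone symplectic manifold of dimension at most eight.
\end{thm}

\begin{cor}\label{cor}
Let $M$ be as in Theorem \ref{main}, and suppose that a strongly non-degenerate $\phi$ has finitely many contractible periodic points. Then all of them are fixed, their number is $\dim H_*(M;\Q)$, and $H_*(M;\Z)$ has no torsion.
\end{cor}

\begin{remark}
The obstacle to dropping semisimplicity is that the boundary depth may be unbounded, as it is on $S^2\times T^2$; see \cite{Us}. A map with superfluous fixed points and no further periodic points has bars whose lengths grow linearly under iteration. On such a manifold this growth is not contradictory in itself. We rule it out by a mechanism that uses the iteration formula for the Conley--Zehnder index, and so distinguishes $\phi$ from an arbitrary Hamiltonian diffeomorphism.
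\end{remark}

\begin{remark}
Theorem \ref{main} covers all smooth Fano threefolds and fourfolds, and all Fano $n$-folds of index at least $n-3$, with their monotone forms. It equally covers monotone manifolds which are not K\"ahler or not simply connected. Many of these lie outside the semisimple case even after deformation of the product. Indeed, products of two odd classes are nilpotent, so by Poincar\'e duality a semisimple even part forces the odd cohomology to vanish.
\end{remark}

\begin{remark}
We do not prove Conjecture \ref{conj} in general: monotone manifolds with $N<n-3$ and non-monotone manifolds are not treated. Unlike \cite{Sh,AL}, we do not allow degenerate orbits, and we do not obtain a simple orbit of every large prime period. The inequality $N\ge n-3$ is used only once, in \eqref{eq:delta}.
\end{remark}

The Hofer--Zehnder conjecture is a companion to the Conley conjecture, according to which every Hamiltonian diffeomorphism of a suitable manifold has infinitely many periodic points \cite{SZ,Hi,Gi}. The latter holds unless $\om$ and $c_1$ are both positive on some sphere \cite{GG3}. Together with Theorem \ref{main}, this gives Conjecture \ref{conj} in dimension at most eight whenever $[\om]$ and $c_1$ are linearly dependent on $\pi_2(M)$, for instance whenever $b_2(M)=1$.

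Other features of a map are also known to force infinitely many periodic points. They include a hyperbolic fixed point on certain manifolds \cite{GG2}, a homologically non-trivial orbit \cite{Su,BSWX}, and a symplectically degenerate maximum \cite{BSWX}. For the analogue of the conjecture for Reeb flows, see \cite{CGG3,CGG4}.

\subsection{Setup}
A closed symplectic manifold $(M^{2n},\om)$ is \emph{monotone} if $[\om]$ is a positive multiple of $c_1$ on $\pi_2(M)$ and is not zero there. We rescale so that $[\om]=2c_1$ on $\pi_2(M)$. The \emph{minimal Chern number} $N$ is the positive generator of $c_1(\pi_2(M))$. A Hamiltonian diffeomorphism $\phi$ is \emph{strongly non-degenerate} if, for all $k\ge1$ and $x\in\Fix(\phi^k)$, the map $d(\phi^k)_x$ does not have the eigenvalue $1$.

A map with finitely many contractible periodic points has an iterate that fixes all of them. In Sections \ref{sec:prelim}--\ref{sec:colength} we therefore assume:
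\begin{equation}\label{eq:standing}
\text{$\phi$ is strongly non-degenerate, and }\ \Fix(\phi^k)=\Fix(\phi)=:X\ \text{ for all } k\ge1 .
\end{equation}
Our task is to show that $\#X=\dim H_*(M;\Q)$.

\subsection{Overview}
In Section \ref{sec:clusters} we group the points of $X$ into \emph{clusters} according to their augmented action. The augmented action was introduced by Ginzburg and G\"urel \cite{GG1}, and a similar grouping of Reeb orbits is used in \cite{CGG3}. For large iterates the clusters filter the Floer complex. By Shelukhin's Smith-type estimate there is no differential inside a cluster, so the problem is to exclude differentials between clusters.

The pair-of-pants product turns the even part of the top cluster into a unital algebra $A$ over $\F_2$. The negative iterates of $\phi$ give the dual space $A^*$ and a map of $A$-modules $\kappa\colon A^*\to A$. If $\kappa$ is invertible, then the top cluster splits off and we can pass to the next one.

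In Section \ref{sec:equiv} we use Seidel's equivariant product \cite{Se} to embed $A[u]$ in a larger $\F_2[u]$-lattice $J$. The colength of the embedding is the degree of a determinant, and Seidel's local computation expresses it as a sum of indices of orbits. We show that the colength is monotone in the iterate, while recurrence lets us reflect all the indices. It follows that
\begin{equation}\label{eq:balance}
\dim J/A[u]=\tfrac n2\dim A .
\end{equation}
This is reminiscent of Hattori's lemma \cite{Ha} on the symmetry of the weights of a circle action.

In Section \ref{sec:colength} we compute the same number algebraically. The image of $\kappa$ is self-dual, and the kernel of $\kappa$ has square zero, which makes the equivariant product divisible by $u$ on it. When $N\ge n-3$ these two facts give $\dim J/A[u]<\frac n2\dim A$ unless $\kappa$ is invertible. Section \ref{sec:proof} concludes the proof.

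\section{Preliminaries}\label{sec:prelim}

\subsection{Basic setup}
Let $H$ be a $1$-periodic Hamiltonian generating $\phi$. For $x\in X$ and $k\in\Z\setminus\{0\}$ let $x^k$ be the corresponding orbit of $\phi^k$. Choose a capping $\bar x$, with action $\cA(\bar x)$ and mean index $\Delta(\bar x)$. The Conley--Zehnder index $\mu$ is normalized to be $n$ at a maximum of a small Morse function.

\subsubsection{Ages and weights}
The eigenvalues of $d\phi_x$ on the unit circle form $e(x)\le n$ conjugate pairs $e^{\pm2\pi i\theta_j(x)}$, and the $\theta_j(x)$ are irrational. With their signs chosen according to the Krein type, the iteration formula \cite{SZ,Lo} is
\[
\mu(\bar x^k)=k\Delta(\bar x)+\sum_{j=1}^{e(x)}\bigl(1-2\{k\theta_j(x)\}\bigr),
\]
where $\{\cdot\}$ is the fractional part. Define the \emph{age} and the \emph{augmented action} by
\[
a(x,k)=n-\sum_{j=1}^{e(x)}\bigl(1-2\{k\theta_j(x)\}\bigr)\in(0,2n),\qquad c(x)=\cA(\bar x)-\Delta(\bar x).
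\]
The \emph{degree} of $x^k$ is $|x^k|=n-\mu(\bar x^k)=a(x,k)-k\Delta(\bar x)$ modulo $2N$. Its \emph{weight} is
\[
w(x^k)=\cA(\bar x^k)+n-\mu(\bar x^k)=k\,c(x)+a(x,k).
\]
None of these four quantities depends on the capping. Note that $a(x,-k)=2n-a(x,k)$.

\subsubsection{Return times}
Let $\rho$ be the homomorphism from $\Z$ to a torus whose coordinates are all the $k\theta_j(x)$ and $k\Delta(\bar x)/2N$ modulo $1$. Let $G$ be the closure of its image. The positive integers have dense image in $G$, and so do the negative ones. Fix an open ball $U$ about $0$, of radius less than $1/(100nN)$, which meets $G$ in a ball of a linear subspace.

A \emph{return time} is an integer $k$ with $\rho(k)\in U$ and $|k|\ge k_0$, where the constant $k_0$ is fixed in Section \ref{sec:clusters}. For a return time $k$, both $a(x,k)$ and $a(x,2k)$ are within $1/10$ of one integer $i(x,k)\in[0,2n]$, and
\begin{equation}\label{eq:return}
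i(x,k)=2a(x,k)-a(x,2k),\qquad i(x,k)\equiv|x^k|\equiv|x^{2k}|\pmod{2N}.
\end{equation}
The parity of $i(x,k)$ is that of $n-e(x)$, and we call $x$ \emph{even} or \emph{odd} accordingly. Approximating $\pm\rho(k)$ gives the following.

\begin{lem}\label{lem:reflect}
For every return time $k$ there are arbitrarily large return times $k'$ with $i(\cdot,k')=i(\cdot,k)$, and arbitrarily large ones with $i(\cdot,k')=2n-i(\cdot,k)$.
\end{lem}

\subsection{Floer complexes and operations}\label{sec:ops}
Let $C(k)$ be the integral Floer complex of $\phi^k$ with the Novikov variable set to $1$; see \cite{Fl,MS}. It is free on the $x^k$, $x\in X$, and is $\Z/2N$-graded. Its differential raises the degree and lowers the action. The complex $C(-k)$ is dual to $C(k)$, with $x^{-k}$ dual to $x^k$. Let $C(0)$ be the Floer complex of a small Morse function. Its cohomology is the quantum cohomology $QH(M)$.

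We use the standard operations defined by a genus zero surface $S$ whose cylindrical ends are labelled by integers. An input labelled $k$ can be regarded as an output labelled $-k$. We need to choose the Hamiltonian terms with bounds independent of the labels.

Suppose first that the input and output labels have the same sum. Then there is a map $t\colon S\to\R/\Z$ which is standard of degree $k$ on each end labelled $k$. The Hamiltonian connection $H(t,\cdot)\,dt$ is flat. More generally we allow \emph{defects}. A defect is a small disc around which $t$ has degree $\pm1$ and inside which the connection is cut off radially. It contributes at most $\max|H|$ to the integral of the curvature. Finally we add an arbitrarily small perturbation to achieve transversality.

Suppose that an operation or homotopy of degree $d\in\{-1,0,1\}$ uses data of total curvature at most $R$, and that $y^k$ occurs in its value on $x_1^{k_1},\dots,x_l^{k_l}$. The energy identity, combined with the dimension formula, gives
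\begin{equation}\label{eq:weight}
w(y^k)\le\sum_\nu w(x_\nu^{k_\nu})+d+R .
\end{equation}
For flat data the difference of the two sides is the energy of the solution.

\subsection{The shortest bar}
For a prime $p$, let $\beta_{\min}(\psi;\F_p)\in(0,\infty]$ be the length of the shortest finite bar of a non-degenerate map $\psi$. Equivalently, it is the least energy of a non-zero matrix entry of the Floer differential modulo $p$.

\begin{thm}[\cite{Sh}; see \cite{CGG1} for $p=2$]\label{thm:smith}
If $M$ is monotone, $\psi^p$ is non-degenerate and $\Fix(\psi^p)=\Fix(\psi)$, then $\beta_{\min}(\psi^p;\F_p)\ge p\,\beta_{\min}(\psi;\F_p)$.
\end{thm}

We recall why this is contained in the proof of the Smith-type inequality in \cite[Section 7]{Sh}; see also \cite[Section 5.4]{AL}. There it is shown that the bar-length spectrum of the $\Z_p$-Tate complex of $\psi^p$ consists of two copies of $p$ times the spectrum of $\psi$. The Tate complex has $2\#\Fix(\psi)$ generators, so it has no additional bars of length zero. Hence every matrix entry of its differential has energy at least $p\beta_{\min}(\psi;\F_p)$. The Floer differential of $\psi^p$ is one of the components of that differential.

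\section{Clusters and their products}\label{sec:clusters}

\subsection{Blocks}
For a value $c$ of the augmented action, the \emph{cluster} $X_c$ is the set of $x\in X$ with $c(x)=c$. Let $W_c(k)$ be the span of the $x^k$ with $x\in X_c$. Ages are bounded, so \eqref{eq:weight} gives
\begin{equation}\label{eq:coarse}
k\,c(y)\le\sum_\nu k_\nu\,c(x_\nu)+R_0
\end{equation}
for all operations and homotopies with at most five ends and ten defects. The constant $R_0$ does not depend on the labels, and ends labelled $0$ contribute $0$ to the sum. Fix $k_0$ so that $k_0|c-c'|$ is much larger than $R_0+10\max|c(x)|$ for any two distinct values $c,c'$.

For $k\ge k_0$ the subgroups $F_c=\bigoplus_{b\le c}W_b(k)$ form a filtration of $C(k)$. It is preserved by the differential and by the action of $C(0)$.

The \emph{$c$-block} of an operation is the part of it in which every end with non-zero label carries a point of $X_c$.

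\begin{lem}\label{lem:block}
If two operations are composed along an end labelled $k$ with $|k|\ge k_0$, then the $c$-block of the composite is the composite of the $c$-blocks.
\end{lem}

\begin{proof}
Let $y^k$ be the intermediate orbit, and suppose that all the other orbits lie in $X_c$. Inequality \eqref{eq:coarse} for the first operation bounds $k(c(y)-c)$ from above. For the second operation it bounds the same number from below. By the choice of $k_0$ we get $c(y)=c$.
\end{proof}

So for $|k|\geq k_0$ the block of the differential makes $W_c(k)$ a complex. Blocks of chain maps are chain maps, and blocks of homotopies are homotopies. A cylinder with one defect defines a continuation map $\iota\colon W_c(k)\to W_c(k+1)$, and the opposite defect gives a homotopy inverse.

\begin{lem}\label{lem:zero}
For $|k|\ge k_0$ the differential of $W_c(k)$ is zero over $\Z$.
\end{lem}

\begin{proof}
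A matrix entry of this differential has energy $a(x,k)-a(y,k)+1<2n+1$. Fix a prime $p$. By Theorem \ref{thm:smith}, $\beta_{\min}(\phi^{p^j};\F_p)>2n+1$ for large $j$, so the differential of $W_c(p^j)$ vanishes modulo $p$. By continuation, the cohomology of $W_c(k)\otimes\F_p$ has dimension $\#X_c$ for all $k\ge k_0$. Thus the differential is divisible by every prime. Negative $k$ follow by duality.
\end{proof}

\begin{lem}\label{lem:indep}
Suppose that each label of $S$ is either $0$ or at least $k_0$ in absolute value. Then the map induced on cohomology by the $c$-block depends only on the labels.
\end{lem}

\begin{proof}
By Lemma \ref{lem:block} it is enough to join two choices of data by a path along which the number of defects stays bounded. The only point to check is the homotopy class of $t$ relative to the ends. These classes form a torsor over $H^1(S,\partial S;\Z)\cong H_1(S;\Z)$, which is generated by loops around the ends. To change the class by such a generator, create two opposite defects, carry one of them around the loop, and cancel them again.
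\end{proof}

In particular, rotating the time circle by an integer acts as the identity on $W_c(k)$. We use $\iota$ to identify all $W_c(k)$ with $k\ge k_0$ with one group $W_c$, and all $W_c(k)$ with $k\le-k_0$ with its dual $W_c^*$. By Lemmas \ref{lem:block} and \ref{lem:indep}, the blocks of the pair-of-pants product commute with $\iota$ and satisfy the usual commutativity, associativity and cyclic symmetry. They depend only on the signs of the three labels, so there are four of them:
\[
W_c\times W_c\to W_c,\qquad W_c\times W_c^*\to W_c^*,\qquad W_c^*\times W_c^*\to W_c^*,\qquad W_c\times W_c^*\overset{\circ}{\longrightarrow}W_c .
\]
We write the first three by juxtaposition. The first makes $W_c$ a ring, and the second is the dual module structure. In addition, $QH(M)$ acts on every $W_c$.

\subsection{Unital and split clusters}
\begin{definition}
The cluster $c$ is \emph{unital} if the commutative ring $W_c\otimes\F_2$ has a unit. It is \emph{split} if some class $e_c\in QH(M;\Z)$ acts on $W_c$ as the identity modulo $2$, and as zero on $W_b$ for all $b\ne c$.
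\end{definition}

For a unital cluster, let $A$ and $A^*$ be the even parts of $W_c\otimes\F_2$ and $W_c^*\otimes\F_2$. Define
\[
\kappa\colon A^*\to A,\qquad\kappa(\ell)=1\circ\ell .
\]
Associativity and cyclic symmetry give, for $\alpha\in W_c\otimes \F_2$ and $\ell,\ell'\in A^*$,
\begin{equation}\label{eq:kappa}
\alpha\circ\ell=\alpha\,\kappa(\ell)=1\circ(\alpha\ell),\qquad\ell\ell'=\kappa(\ell)\ell',\qquad\br{\kappa(\ell),\ell'}=\br{1,\ell\ell'} .
\end{equation}
For the middle identity, give $\ell,\ell'$ labels $-l,-l'$ and give $1$ a label $m$ with $l+k_0\le m\le l+l'-k_0$. Then $(1\circ\ell)\ell'=1(\ell\ell')$. Thus $\kappa$ is homogeneous, $A$-linear and self-adjoint, and its image is an ideal.

\begin{lem}\label{lem:unital}
If every cluster $b>c$ is split, then $c$ is unital.
\end{lem}

\begin{proof}
Work modulo $2$. The class $e=1-\sum_{b>c}e_b$ acts as zero on $W_b$ for $b>c$, and as the identity on $W_c$. Take a cycle in $C(k_0)$ representing the unit of $QH(M)$ and apply $e$ to it repeatedly. Each application lowers the filtration level as long as that level exceeds $c$. So we obtain a cycle $v\in F_c$ representing a power $e^m$. Let $\bar v$ be its component in $W_c$.

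Multiplication by $v$, as a map $C(l)\to C(l+k_0)$, is homotopic to $\iota^{k_0}\circ e^m$. The homotopy shifts weights by an amount independent of $l$. For large $l$ it therefore preserves the filtration, and the two maps agree on $W_c$. The second map is the identity there. By \eqref{eq:coarse} the components of $v$ in lower clusters do not contribute to the first, which is therefore multiplication by $\bar v$. The product on $W_c$ does not depend on the labels, so $\bar v$ is a unit.
\end{proof}

\begin{lem}\label{lem:split}
If $c$ is unital and $\kappa$ is surjective, then $c$ is split.
\end{lem}

\begin{proof}
Let $k=k_0$. Choose $\alpha\in W_c(k)$ and $\ell\in W_c(-k)$, of even degree, such that $\alpha\equiv1$ and $\kappa(\ell)\equiv1$ modulo $2$. Let $e_c\in C(0)$ be their pair-of-pants product. By Lemma \ref{lem:zero}, the boundaries $d\alpha$ and $d\ell$ in the full complexes involve only orbits with a smaller value of $kc(\cdot)$, respectively $-kc(\cdot)$. By \eqref{eq:coarse}, products in which $\alpha$ or $\ell$ is replaced by its boundary cannot reach $C(0)$. Hence $e_c$ is a cycle.

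Let $l\gg k$ and consider the associativity homotopy between $\xi\mapsto(\alpha\ell)\xi$ and $\xi\mapsto\alpha(\ell\xi)$ on $C(l)$. For the same reason, the terms containing $d\alpha$ or $d\ell$ do not contribute to the component $W_b(l)\to W_b(l)$. So $e_c$ acts on $W_b$ by this component of $\xi\mapsto\alpha(\ell\xi)$. If $y^{l-k}$ is an intermediate orbit, then \eqref{eq:coarse}, applied to both products, gives
\[
\bigl|(l-k)(c(y)-b)-k(b-c)\bigr|\le R_0 .
\]
As $l\gg k$, this forces $c(y)=b$ and then $b=c$. For $b=c$ the map is $\xi\mapsto\alpha(\xi\circ\ell)$, which is the identity modulo $2$ by \eqref{eq:kappa}.
\end{proof}

The last lemma of this section uses the regularity of constant pairs of pants, as in \cite{Se,CGG2}.

\begin{lem}\label{lem:local}
Let $c$ be unital and let $k>0$ be a return time. If $x\in X_c$ and $i(x,k)=0$, then $x^k\in\kappa(A^*)$.
\end{lem}

\begin{proof}
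We have $e(x)=n$, all $\{k\theta_j(x)\}$ are small, and $a(x,k)=2\sum_j\{k\theta_j(x)\}$. Choose $l\ge k_0$ with $\rho(-l)$ very close to $\rho(k)/2\in G$. Then
\[
a(x,k+l)+a(x,-l)=a(x,k).
\]
Compute $x^{k+l}\circ x^{-l}$ with flat data. A solution with output $y^k$, $y\in X_c$, has energy $a(x,k)-a(y,k)$. The only solution of zero energy is the flat section through $x$, and the displayed equality says that its index is zero. The energy identity for the linearized equation shows that an element of its kernel is parallel, and hence zero because it decays. So this solution is regular. By Gromov compactness, after a small perturbation we get
\[
x^{k+l}\,\kappa(x^{-l})=x^{k+l}\circ x^{-l}=x^k+\bigl(\text{a sum of }y^k\text{ with }a(y,k)<a(x,k)\bigr).
\]
These points $y$ also have $i(y,k)=0$. Since $\kappa(A^*)$ is an ideal, the lemma follows by induction on the age.
\end{proof}

\section{The $\Z_2$-equivariant Floer cohomology of a cluster}\label{sec:equiv}

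In this section $c$ is a unital cluster, and $W(k)=W_c(k)\otimes\F_2$.

\subsection{Equivariant operations}
Let $C(2k)\otimes\F_2[h]$, with $|h|=1$, be Seidel's equivariant Floer complex for the half-turn of the time circle \cite{Se}. For the monotone case see \cite[Section 2.2]{CGG1} and \cite{Sh}. It is the invariant part of a Morse--Floer complex over $S^\infty$, and $h$ acts as the generator of $H^1(\R P^\infty;\F_2)$.

A surface as in Section \ref{sec:ops} with an involution preserving $t$ defines an equivariant operation, by coupling the Floer equation to gradient lines in $S^\infty$. A path of such surfaces defines a homotopy. Our surfaces are double covers, with $t$ and the defects pulled back from the quotient. For a term $h^jy^k$, inequality \eqref{eq:weight} holds with $w(y^k)+j$ on the left. So only finitely many powers of $h$ occur for given labels, and the perturbations can be kept as small as we like. Moreover \eqref{eq:coarse} is still valid, so Lemma \ref{lem:block} and the proof of Lemma \ref{lem:indep} apply.

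Let $\cW(k)=W(2k)[h]$ be the block of the equivariant complex. We use three operations on these blocks. All labels below have absolute value at least $k_0$.

\begin{itemize}
\item[(a)] The sphere with the involution $z\mapsto-z$, inputs at $\pm1$ and an output at $\infty$ gives Seidel's product $\wp$. For $\alpha\in W(k)$ the element $\alpha\otimes\alpha$ is an invariant cycle, and we put $P(\alpha)=\wp(\alpha\otimes\alpha)\in\cW(k)$.
\item[(b)] Add an input at $0$, on which the involution acts by the half-turn. Inserting $\alpha\otimes\alpha$ at $\pm1$, for $\alpha\in W(l)$, gives an $\F_2[h]$-linear map $Q_\alpha\colon\cW(k)\to\cW(k+l)$.
\item[(c)] The cylinder with two inputs, together with the cup product on $\R P^\infty$, gives a pairing $\br{\cdot,\cdot}\colon\cW(k)\times\cW(-k)\to\F_2[h]$.
\end{itemize}
The map $Q_\alpha$ is the Floer-theoretic counterpart of the operator $Q\Sigma_\alpha$ of Seidel and Wilkins \cite{SW}. A Cartan relation of the module type used below goes back to Wilkins \cite{Wi}.

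Seidel's non-vanishing theorem (\cite[Proposition 6.7]{Se}, \cite[Section 2.2]{CGG1}) states, in our conventions, that for $x\in X_c$
\begin{equation}\label{eq:seidel}
P(x^k)=h^{2a(x,k)-a(x,2k)}x^{2k}+\bigl(\text{terms }h^jy^{2k}\text{ with }j+a(y,2k)<2a(x,k)\bigr).
\end{equation}

\begin{lem}\label{lem:relations}
The differential of $\cW(k)$ is zero. The map $P$ is additive, and its image spans $\cW(k)$ over $\F_2(h)$. Modulo $h$, the map $Q_\alpha$ is multiplication by $\alpha^2$ and the pairing is the ordinary one. Finally,
\begin{equation}\label{eq:cartan}
Q_\alpha P(\alpha')=P(\alpha\alpha'),\qquad\br{Q_\alpha\xi,\eta}=\br{\xi,Q_\alpha\eta},
\end{equation}
where $\alpha\alpha'$ stands for the product determined by the signs of the labels.
\end{lem}

\begin{proof}
By \eqref{eq:seidel} the cycles $P(x^k)$ span $\cW(k)$ over $\F_2(h)$, so the differential vanishes. The cross term in $(\alpha+\alpha')\otimes(\alpha+\alpha')$ becomes a boundary after multiplication by $h$. Since $\cW(k)$ has no torsion, $P$ is additive. The constant term in $h$ of an equivariant operation is the ordinary operation for the same surface, which gives the statements modulo $h$.

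For the first relation, consider a sphere with two inputs $\alpha,\alpha'$, one output, and an interior marked point. Take its double cover branched at the marked point and at the output. Degenerating so that $\alpha'$ and the marked point lie on one component gives $Q_\alpha P(\alpha')$. Degenerating so that $\alpha$ and $\alpha'$ lie on one component gives $P(\alpha\alpha')$, because that component lifts to two disjoint pairs of pants with equal data. A path between the two degenerations gives the relation. In the second relation both sides are defined by the surface in (b), with $\infty$ regarded as an input.
\end{proof}

\subsection{Separation of the even part}
Put $u=h^2$. Let $\cW^0(k)$ be the part of $\cW(k)$ of even total degree. It is a free $\F_2[u]$-module and contains the image of $P$. Let $J(k)$ be the intersection of $\cW^0(k)$ with the $\F_2(u)$-span of $P(W^\ev(k))$.

\begin{prop}\label{prop:even}
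Let $k$ be a return time, of either sign. Reduction modulo $h$ gives an isomorphism $J(k)/uJ(k)\to W^\ev(2k)$, and
\[
\dim_{\F_2}J(k)\big/P\bigl(W^\ev(k)\bigr)[u]=\frac12\sum_{x\in X_c\ \mathrm{even}}i(x,k).
\]
\end{prop}

\begin{proof}
With the usual coherent orientations, the Morse--Floer complex over $S^\infty$ and the product $\wp$ are defined over $\Z$; compare the treatment of signs in \cite{ShZ}. So $\cW(k)$ carries a Bockstein operator $B$. As in any Borel cohomology,
\[
B(h\xi)=h^2\xi+hB(\xi).
\]
On an integral generator $x^{2k}$, the equivariant differential begins with $dx^{2k}\pm h(1-\tau)x^{2k}$, where $\tau$ is the half-turn. In the block, $d=0$ by Lemma \ref{lem:zero} and $\tau=1$ by Lemma \ref{lem:indep}. Hence $B(x^{2k})\in h^2\cW(k)$. It follows that $\Pi=h^{-1}B$ is a well-defined $\F_2[u]$-linear endomorphism of $\cW^0(k)$.

Every $\alpha\in W(k)$ of pure parity lifts to an integral cycle of the block. The tensor square of the lift is invariant under the swap if $\alpha$ is even, and anti-invariant if $\alpha$ is odd. Therefore $\Pi=0$ on $P(W^\ev)$ and $\Pi=1$ on $P(W^\odd)$. These two spaces span $\cW^0(k)$ over $\F_2(u)$, so $\Pi$ is a projection with kernel $J(k)$. For even $x$, the element $(1-\Pi)x^{2k}$ of $J(k)$ reduces to $x^{2k}$ modulo $h$. Since $J(k)$ has rank $\dim W^\ev$, the first claim follows.

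Write $P$ as a matrix in the basis of $\cW^0(k)$ formed by the $x^{2k}$ with $x$ even and the $hx^{2k}$ with $x$ odd. By \eqref{eq:seidel} and \eqref{eq:return}, the degree in $u$ of any principal minor is the sum of the degrees of its diagonal entries. These are $i(x,k)/2$ for even $x$ and $(i(x,k)-1)/2$ for odd $x$. Let $D^\ev$ and $D^\odd$ be their sums over the even and the odd points.

The colength of $P(W^\ev)[u]$ in $J(k)$ is the degree of the greatest common divisor of the maximal minors of the even columns. So it is at most $D^\ev$. In the same way, the colength of $P(W^\odd)[u]$ in $\operatorname{im}\Pi$ is at most $D^\odd$. Since $\cW^0(k)=J(k)\oplus\operatorname{im}\Pi$, the two colengths add up to $\deg\det P=D^\ev+D^\odd$. Both inequalities are therefore equalities.
\end{proof}

\subsection{The lattices $J$ and $J^*$}
Using $P$, we regard $J(k)$ as an $\F_2[u]$-lattice in $A(u)=A\otimes\F_2(u)$ if $k>0$, and in $A^*(u)$ if $k<0$. It contains $A[u]$, respectively $A^*[u]$. By \eqref{eq:cartan}, for even $\alpha$ the map $Q_\alpha$ sends $J(k)$ to $J(k+l)$, and in these coordinates it is multiplication by $\alpha$. Put $r=\dim A$.

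\begin{prop}\label{prop:lattices}
The lattices $J=J(k)$ and $J^*=J(-k)$ do not depend on the positive return time $k$. They have the following properties.
\begin{enumerate}
\item $\dim J/A[u]=nr/2$.
\item $AJ\subset J$, $AJ^*\subset J^*$ and $JA^*\subset J^*$.
\item If $\alpha\in A$ and $\alpha^2=0$, then $\alpha J\subset uJ$. If $\kappa(\ell)=0$, then $J\ell\subset uJ^*$.
\item $\kappa(J^*)\subset J$, and $J/\kappa(J^*)$ has no $u$-torsion.
\item There is $g\in A[u]$ such that $(j,j^*)\mapsto\br{gj,j^*}$ is a perfect pairing $J\times J^*\to\F_2[u]$. For every subquotient $Y$ of the $A$-module $A$, the polynomial $\det(g|_Y)$ has degree $n\dim Y$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $k$ and $k'\ge k+k_0$ be positive return times. The operator $Q_1$ gives inclusions $J(k)\subset J(k')$ and $J(-k')\subset J(-k)$. Put $\Sigma(k)=\sum i(x,k)$, summed over the even $x\in X_c$. By Proposition \ref{prop:even}, $\Sigma(k)\le\Sigma(k')$. Applying Lemma \ref{lem:reflect} twice, we obtain
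\[
\Sigma(k)\le2nr-\Sigma(k)\le\Sigma(k).
\]
So $\Sigma(k)=nr=\Sigma(-k)$ for every return time. All the lattices therefore have colength $nr/2$, and the inclusions are equalities. This proves the independence of $k$, and (1).

For (2), use $Q_\alpha$ with $\alpha$ labelled $k'-k$, and $Q_\ell\colon J(k)\to J(-k)$ with $\ell$ labelled $-2k$.

In the situation of (3), these operators vanish modulo $h$, because $\alpha^2=0$ or $\ell^2=\kappa(\ell)\ell=0$. By Proposition \ref{prop:even}, an element of $J(\pm k)$ which is divisible by $h$ lies in $uJ(\pm k)$. This proves (3).

For (4), take the unit labelled $2k$. In our coordinates $Q_1\colon J(-k)\to J(k)$ is $\kappa$. Its reduction modulo $u$ is multiplication by $1^2=1$ from $W^\ev(-2k)$ to $W^\ev(2k)$, which is again $\kappa$. So its rank does not drop at $u=0$, and its cokernel has no $u$-torsion.

For (5), put $\Gamma_k(\alpha,\ell)=\br{P\alpha,P\ell}$ for $\alpha\in A$ and $\ell\in A^*$, labelled $k$ and $-k$. By parity it lies in $\F_2[u]$. By \eqref{eq:cartan}, $\Gamma_{k'}(\alpha'\alpha,\ell)=\Gamma_k(\alpha,\alpha'\ell)$. Taking $\alpha'=1$ shows that $\Gamma_k$ does not depend on $k$. Hence $\Gamma_k(\alpha,\ell)=\br{g\alpha,\ell}$ for some $g\in A[u]$, and $\br{g\,\cdot,\cdot}$ is the restriction of the equivariant pairing to $J\times J^*$.

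Abbreviate $i(x)=i(x,k)$. By \eqref{eq:seidel}, the coefficient of $y^{2k}$ in $P(x^k)$ has degree at most $2i(x)-i(y)$ in $h$. The same holds for $-k$, with $i$ replaced by $2n-i$. By \eqref{eq:weight} with nearly flat data, $\br{x^{2k},y^{-2k}}$ has degree at most $i(x)-i(y)$ in $h$. Adding these bounds gives
\[
\deg_u\br{gx^k,y^{-k}}\le n+i(x)-i(y).
\]
So $u^{-n}g$ is conjugate to a matrix over $\F_2[u^{-1}]$, and $\deg\det g\le nr$.

Let $D\in\F_2[u]$ be the determinant of the pairing on $J\times J^*$. It is non-zero, since the pairing is perfect modulo $u$. The two lattices have total colength $nr$, so $\deg\det g=nr+\deg D$. Hence $D$ is constant and the pairing is perfect. Moreover $u^{-n}g$ is conjugate to a matrix that is regular and invertible at $u=\infty$. Thus every eigenvalue of $g$ has degree exactly $n$, which gives the last assertion.
\end{proof}

\section{Upper bound on the colength}\label{sec:colength}

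In this section we prove the following.

\begin{thm}\label{thm:kappa}
Suppose that $N\ge n-3$ and that the cluster $c$ is unital. Then $\kappa\colon A^*\to A$ is an isomorphism.
\end{thm}

\subsection{Gradings and local lengths}
Extend all objects linearly to $\K=\overline{\F}_2$. Proposition \ref{prop:lattices} remains true. For (3), note that the set of elements of square zero is a subspace defined over $\F_2$.

Grade $A$ and $A^*$ over $\Z/N$ by half the degree. The map $P$ doubles degrees. So $J$ and $J^*$ are graded modules for the \emph{doubled grading}, in which $u$ has degree $1$ and an element of $A$ or $A^*$ of degree $j$ has degree $2j$. Both pairings have half-degree $-n$, so $g$ has degree $n$ in the doubled grading. In particular:
\begin{equation}\label{eq:geven}
\text{if $N$ is even, then $g$ contains only powers $u^j$ with $j\equiv n\bmod2$.}
\end{equation}

The primitive idempotents of the degree zero part of $A$ split $A$ into a product of graded algebras. They split $A^*$, $J$, $J^*$, $g$ and $\kappa$ accordingly. In each factor, every homogeneous element is either invertible or nilpotent. The nilpotent ones span the unique maximal graded ideal, and the quotient is
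\[
K=\K[y]/(y^m-1),\qquad\deg y=N/m,
\]
for some divisor $m$ of $N$. Every finite-dimensional graded module over the factor has a graded composition series whose factors are shifts of $K$. The dual of the factor has a unique minimal graded submodule, namely $K^*$.

A subquotient $Y$ of $A$ or $A^*$ inherits a lattice $J_Y\supset Y[u]$ from $J$ or $J^*$. For $\lambda\in\K$, let $z_\lambda(Y)$ be the length of $J_Y/Y[u]$ at $u=\lambda$, and let $z(Y)=\sum_\lambda z_\lambda(Y)$. These numbers are additive in filtrations. If $Y$ is a subquotient of the $A$-module $A$, and $Y^*$ is the dual subquotient of $A^*$, then Proposition \ref{prop:lattices}(5) gives
\begin{equation}\label{eq:dual}
z_\lambda(Y)+z_\lambda(Y^*)=\ord_\lambda\det(g|_Y),\qquad z(Y)+z(Y^*)=n\dim Y .
\end{equation}

\begin{lem}\label{lem:iso}
If $\kappa$ is invertible on a factor $A'$, then $z(A')=\frac n2\dim A'$.
\end{lem}

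\begin{proof}
Choose $\ell$ such that $\kappa(\ell)$ is the unit of $A'$. Then $j\mapsto j\ell$ is inverse to $\kappa$ on this factor. By Proposition \ref{prop:lattices}(2) and (4), both maps preserve the lattices. So $z(A')=z(A'^*)$, and \eqref{eq:dual} applies.
\end{proof}

\begin{lem}\label{lem:lower}
If $\kappa$ is not invertible on a factor with graded residue algebra $K$, then $z(K)\ge m(N+1)/2$.
\end{lem}

\begin{proof}
Let $\pi\colon A\to K$ be the projection, and fix a positive return time $k$. The image of $\kappa$ in the factor is a proper graded ideal, so $\pi\circ\kappa=0$. By Lemma \ref{lem:local}, $\pi(x^k)=0$ whenever $i(x,k)=0$.

Go through the even points of $X_c$ in order of increasing age $a(\cdot,k)$, and keep a point if its image under $\pi$ is independent of the images of the earlier ones. This gives points $x_1,\dots,x_m$ whose images form a homogeneous basis of $K$. The dual basis of $K^*\subset A^*$ has the form
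\[
\ell_\nu=x_\nu^{-k}+\bigl(\text{a combination of }y^{-k}\text{ with }y\notin\{x_1,\dots,x_m\},\ a(y,-k)\le a(x_\nu,-k)\bigr).
\]
By \eqref{eq:seidel}, the coefficient of $x_\mu^{-2k}$ in $P(\ell_\nu)$ has degree at most $2a(x_\nu,-k)-a(x_\mu,-2k)$ in $h$, with equality exactly when $\mu=\nu$. The determinant of these coefficients is therefore non-zero, of degree $\sum_\nu(n-i(x_\nu,k)/2)$ in $u$. The number $z(K^*)$ is the degree of the greatest common divisor of all maximal minors of $P|_{K^*}$, so it is at most this degree. By \eqref{eq:dual},
\begin{equation}\label{eq:carriers}
z(K)\ge\sum_\nu i(x_\nu,k)/2 .
\end{equation}
The numbers $i(x_\nu,k)/2$ are positive integers. By \eqref{eq:return}, their residues modulo $N$ run through the $m$ multiples of $N/m$. Their sum is thus at least $\frac Nm(1+\dots+m)=\frac m2(N+N/m)$.
\end{proof}

\subsection{The strict inequality}

\begin{prop}\label{prop:strict}
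Suppose that $N\ge n-3$. If $\kappa$ is not invertible on a factor $A'$, then $z(A')<\frac n2\dim A'$.
\end{prop}

\begin{proof}
We restrict everything to this factor and call it $A$ again, with $r=\dim A$. Put
\[
s_\lambda=\frac{z_\lambda(K)}m,\qquad s_\lambda^*=\frac{z_\lambda(K^*)}m,\qquad\nu_\lambda=\frac{s_\lambda+s^*_\lambda}2,\qquad\delta_\lambda=s_\lambda^*-s_\lambda .
\]
By \eqref{eq:dual}, $\sum_\lambda\nu_\lambda=n/2$, and $z_\lambda(Y)+z_\lambda(Y^*)=2\nu_\lambda\dim Y$ for every graded subquotient module $Y$. By Lemma \ref{lem:lower},
\begin{equation}\label{eq:delta}
\sum_\lambda\delta_\lambda=n-\frac{2z(K)}m\le n-N-1\le2 .
\end{equation}

\smallskip\noindent\textbf{Step 1: composition factors of $A^*$.}
Let $T=\ker\kappa$. It is a non-zero graded submodule of $A^*$, so it contains $K^*$. Let $Y\cong K$ be a factor in a graded composition series of $A^*$ passing through $K^*$ and $T$. Since $JA^*\subset J^*$, the lattice $J_Y$ contains $J_K\cdot Y$, which is isomorphic to $J_K$. If $Y$ is a factor of $T$, then $J_Y$ even contains $u^{-1}J_K\cdot Y$, by Proposition \ref{prop:lattices}(3). Hence
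\begin{equation}\label{eq:factors}
z_\lambda(Y)\ge ms_\lambda\ \text{ for all }\lambda,\qquad z_0(Y)\ge m(s_0+1)\ \text{ if $Y$ is a factor of }T .
\end{equation}
Taking $Y=K^*$ shows that $\delta_\lambda\ge0$ for all $\lambda$, and that $\delta_0\ge1$. By \eqref{eq:delta}, $\delta_0\le2$.

\smallskip\noindent\textbf{Step 2: the point $u=0$.}
Use the exact value of $z_0(K^*)$, and \eqref{eq:factors} for the other factors of $T$. This gives
\[
z_0(T)-\nu_0\dim T\ge m\,\frac{\delta_0}2+(\dim T-m)\Bigl(1-\frac{\delta_0}2\Bigr)>0 .
\]
Let $I=\kappa(A^*)$. Since $\kappa$ is self-adjoint, $I$ is the annihilator of $T$, and so $I$ is dual to $A^*/T$. The map $\kappa$ identifies $A^*/T$ with $I$. By Proposition \ref{prop:lattices}(4), it also identifies their lattices near $u=0$. So $z_0(A^*/T)=z_0(I)=\nu_0\dim I$. Adding the two contributions and dualizing, we obtain
\begin{equation}\label{eq:atzero}
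z_0(A)<\nu_0r .
\end{equation}

\smallskip\noindent\textbf{Step 3: the other points.}
Suppose that $\delta_\lambda=0$ for all $\lambda\ne0$. Then \eqref{eq:factors} gives $z_\lambda(A^*)\ge\nu_\lambda r$, that is, $z_\lambda(A)\le\nu_\lambda r$, for $\lambda\ne0$. Together with \eqref{eq:atzero}, this proves the proposition.

Suppose from now on that $\sum_{\lambda\ne0}\delta_\lambda>0$. The parts of $J_K/K[u]$ and $J_{K^*}/K^*[u]$ supported away from $0$ are $\Z/N$-graded, and $u$ acts on them invertibly with degree $1$. Their dimensions are thus divisible by $N$, and hence by $m$. So $\sum_{\lambda\ne0}s_\lambda$ and $\sum_{\lambda\ne0}\delta_\lambda$ are integers, and \eqref{eq:delta} forces
\begin{equation}\label{eq:border}
\delta_0=1,\qquad\sum_{\lambda\ne0}\delta_\lambda=1 .
\end{equation}

The doubled grading lets the $N$-th roots of unity in $\K$ act on $A(u)$. This action preserves $J$, rescales $u$, and preserves $g$ up to a scalar. The group has odd order, so it permutes the characters $\psi\colon K\to\K$ transitively. Hence all the polynomials $\psi(g)$ have the same number of non-zero roots, counted with multiplicity. Their product, with multiplicities, is $\det(g|_K)$. So that number is
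\[
2\sum_{\lambda\ne0}\nu_\lambda=2\sum_{\lambda\ne0}s_\lambda+1,
\]
which is odd. For even $N$ this contradicts \eqref{eq:geven}. Therefore $N$ is odd.

\smallskip\noindent\textbf{Step 4: odd $N$ in the case \eqref{eq:border}.}
Now $K\cong\K^m$, and $A$ is the product of local algebras $A_\psi$, one for each character $\psi$. Let $r_\psi=\dim A_\psi$, and let $J_\psi$ be the corresponding summand of $J$. Write $\psi(J_\psi)=f^{-1}\K[u]$ with $f=f_\psi\in\K[u]$. By \eqref{eq:border} and the symmetry between the characters, $\psi(g)/f^2$ is a polynomial with a simple zero at $0$, a simple zero at some $\lambda\ne0$, and no other zeros.

Choose $j\in J_\psi$ with $\psi(j)=1/f$. It is invertible in $A_\psi(u)$. Put
\[
R=A_\psi[u],\qquad L=j^{-1}J_\psi\supset R,\qquad v=gj^2 .
\]
Multiplication by $j$ has determinant $f^{-r_\psi}$. So for every $\mu\in\K$,
\[
z_\mu(A_\psi)=r_\psi\ord_\mu f+\operatorname{length}_\mu(L/R).
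\]
Proposition \ref{prop:lattices}(2) and (5) give $gJJ\subset A[u]$. Hence $vLL\subset R$, and in particular $v\in R$ and $vL\subset R$. Since $\psi(v)=\psi(g)/f^2$, the element $v$ is invertible away from $0$ and $\lambda$. So $L/R$ is supported at these two points.

Let $\mathfrak n=\{\alpha\in A_\psi:\alpha^2=0\}$. By Proposition \ref{prop:lattices}(3), $u^{-1}\mathfrak n\subset L$, so
\[
\operatorname{length}_0(L/R)\ge\dim\mathfrak n .
\]
At $\lambda$, the polynomial $\psi(v)$ has a simple zero. By Weierstrass division, the completion of $R/vR$ at $\lambda$ is isomorphic to $A_\psi$ as an algebra. The ideal $vL/vR\cong L/R$ has square zero, because $(vL)^2\subset vR$. Its completion therefore lies in $\mathfrak n$, and
\[
\operatorname{length}_\lambda(L/R)\le\dim\mathfrak n .
\]
Combining the two estimates gives $z(A_\psi)\le r_\psi\deg f+2\bigl(z_0(A_\psi)-r_\psi\ord_0f\bigr)$.

By symmetry and \eqref{eq:border}, $\deg f=n/2-1$ and $\ord_0f=s_0=\nu_0-\frac12$ for every $\psi$. Summing over $\psi$ and using \eqref{eq:atzero}, we conclude that
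\[
z(A)\le r\Bigl(\frac n2-1\Bigr)+2\bigl(z_0(A)-rs_0\bigr)<r\Bigl(\frac n2-1\Bigr)+r=\frac{nr}2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kappa}]
By Lemma \ref{lem:iso} and Proposition \ref{prop:strict}, every factor $A'$ satisfies $z(A')\le\frac n2\dim A'$, with equality only if $\kappa$ is invertible on it. By Proposition \ref{prop:lattices}(1), the sum over all factors is an equality. So $\kappa$ is invertible over $\K$, and hence over $\F_2$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

Suppose that $\phi$ has finitely many contractible periodic points. Passing to an iterate does not decrease $\#\Fix(\phi)$, so we may assume \eqref{eq:standing}.

We show by downward induction on $c$ that every cluster is split. Suppose that all clusters above $c$ are split. Then $c$ is unital by Lemma \ref{lem:unital}, the map $\kappa$ is invertible by Theorem \ref{thm:kappa}, and $c$ is split by Lemma \ref{lem:split}.

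Take $k\ge k_0$ and consider the spectral sequence of the filtration $F_c$ of $C(k)\otimes\Q$. By Lemma \ref{lem:zero} its first page is $\bigoplus_cW_c\otimes\Q$. Each further differential goes from a subquotient of some $W_c\otimes\Q$ to a subquotient of $W_b\otimes\Q$ with $b<c$, and it commutes with the action of $e_c$. The class $e_c$ acts on $W_c$ with odd determinant, so it is invertible on the source. It is zero on the target. Hence all the differentials vanish, and
\[
\#X=\dim H^*(C(k)\otimes\Q)=\dim H_*(M;\Q).
\]
This contradicts the hypothesis of the theorem.\qed

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\phi^l$ be an iterate satisfying \eqref{eq:standing}. For every prime $p$, Floer's theorem \cite{Fl,MS} and Theorem \ref{main} give
\[
\dim H_*(M;\Q)\le\dim H_*(M;\F_p)\le\#\Fix(\phi)\le\#\Fix(\phi^l)\le\dim H_*(M;\Q).
\]
So equality holds throughout, which gives all three assertions.
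\end{proof}

\begin{remark}
The same proof applies on \emph{every} closed monotone manifold if no contractible periodic point of $\phi$ has more than four eigenvalues on the unit circle. In that case $i(x,k)\ge n-2$ for all $x$, so \eqref{eq:carriers} gives the bound $\sum_\lambda\delta_\lambda\le2$ of \eqref{eq:delta} directly.
\end{remark}

\end{document}
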